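\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Prob}{Problem}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\cE{{\mathcal E}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\let\le=\leqslant
\let\ge=\geqslant

\begin{document}
\title{Order of growth of the number of zeros of Abelian integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the integral of a polynomial 1-form of degree $d$ over a
family of ovals of an arbitrary Hamiltonian of degree $n+1$ has at most
$Cn^3(d+n^3)$ isolated zeros. For $d\ge n$ and $n$ large we construct
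real examples with $cn^3d$ zeros. Thus for $d\ge n^3$ the answer to the
tangential Hilbert 16th problem for one family of ovals is $n^3d$, up
to an absolute constant factor.

For $d=n$ the maximal number of zeros on all ovals together is shown to
lie between $cn^4$ and $Cn^8$. The previous bounds were of order
$n^2\log^2n$ and $n^{12}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Zeros of Abelian integrals: the problem, known bounds and new
results}

This paper gives an upper and a lower bound for the number of zeros of
a complete Abelian integral. Both depend only on the degrees of the
Hamiltonian and of the form. They have the same order of magnitude when
the second degree is at least the cube of the first.

\subsection{The counting problem}
Let $H\in\R[x,y]$ have degree at most $n+1$, $n\ge2$, and let
$\omega=P\,dx+Q\,dy$ be a real polynomial form. As in \cite{NY}, we put
$\deg\omega=\max(\deg P,\deg Q)+1$ and assume $\deg\omega\le d$. An
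\emph{oval} is a compact component of a real level curve that contains
no critical point of $H$. A continuous family of ovals
$\delta(t)\subset\{H=t\}$ defines the Abelian integral
\begin{equation}\label{ai}
 I(t)=\oint_{\delta(t)}\omega .
\end{equation}
Each sign change of $I$ gives rise to a limit cycle of
$dH+\e\omega=0$ for small $\e\ne0$.

\begin{Prob}[{\cite[Problem 1]{NY}}]\label{prob}
Estimate the largest possible number $Z(n,d)$ of isolated zeros of
\eqref{ai}, counted with multiplicities.
\end{Prob}

We write $Z_{\rm tot}(n,d)$ for the analogous maximum when the zeros on
all families of ovals of the same Hamiltonian are added. The letters
$C,c$ denote positive absolute constants, which may change from line to
line.

\subsection{Upper bounds and Picard--Fuchs equations}
Finiteness of these numbers is due to Khovanskii \cite{Kh} and
Varchenko \cite{Va}. Novikov and Yakovenko \cite{NY} constructed a
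Picard--Fuchs system with explicitly bounded coefficients. They deduced
a bound $(2+R)^{N(n,d)}$, where $N$ is a tower of exponents, for a
suitably normalized $H$. It applies to zeros at distance $1/R$ from the
critical values, or to all zeros if the critical values are $1/R$ apart.
The first explicit bound without restrictions, a double exponential, was
found in \cite{BNY}, and a bound linear in $d$ in \cite{BD}.

Very recently Dong, Liu and Sun \cite{DLS} proved the polynomial bound
\begin{equation}\label{dls}
 Z_{\rm tot}(n,d)<13n^{12}+18n^9\max(d-1-n,0).
\end{equation}
Without the factor that accounts for the number of ovals, their
expression is of order $n^{10}+n^7d$.

\subsection{Lower bounds}
For a generic $H$ and $d\ge n$, the integrals \eqref{ai} form a space
of dimension $O(nd)$, see \cite{Ga}. The best lower bound known to us
exceeds this dimension only by logarithms:
$Z_{\rm tot}(n,n)\ge cn^2\log^2n$, by Qin and Sun \cite{QS}.

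More is known for limit cycles of general vector fields of degree $n$.
An exponent larger than $2$ was obtained in \cite{LQS}, and Lundberg
\cite{Lu} found $cn^4$ cycles. His Melnikov functions are integrals of
\emph{rational} forms, so they give no bound in Problem~\ref{prob}.

\subsection{The main results}
Theorems~\ref{lower} and~\ref{upper} below show that
\begin{equation}\label{main}
 c\,n^3d\le Z(n,d)\le C\,n^3(d+n^3).
\end{equation}
The left inequality is proved for $d\ge n\ge n_0$, and the right one for
all $n$ and $d$. The upper bound also holds for complex zeros in a
triangle, with complex $H$, $\omega$ and cycles. No normalization of $H$
and no separation from or between critical values is assumed.

It follows that $Z(n,d)\asymp n^3d$ for $d\ge n^3$
(Corollary~\ref{sharp}). Moreover, \eqref{dls} improves to
$Z_{\rm tot}(n,d)\le Cn^5(d+n^3)$ (Corollary~\ref{total}). For $d$ much
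smaller than $n^3$ we do not find the exact order; see
\S\ref{discussion}.

\subsection{Methods and their sources}
The examples come from a pencil of hyperelliptic curves with a single
pair of non-real branch points $z(t),\bar z(t)$. By the Cauchy theorem,
an alternating sum of real periods behaves like $\Re z(t)^N$ modulo a
polynomial. We make $\arg z(t)$ oscillate about $n^2$ times, take $N$ of
order $nd$, and join the ovals into one. Lundberg's use of the Poisson
integral \cite{Lu} suggested looking for a real integral governed by a
complex point.

The upper bound starts from the same objects as \cite{DLS}. One
differentiates $I$ to remove residues, applies a Rolle inequality, and
controls Wronskians by the Hodge norms of exterior products. Section
\ref{hodge} is essentially a self-contained account of these ideas. The
new part is \S\ref{local}. In wide annuli we replace Petrov's argument,
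used in \cite{BNY,DLS}, by a choice of Wronskians adapted to the
monodromy. All local estimates involve one global measure, so they can
be added without loss.

\section{Hyperelliptic pencils and integrals with many zeros}

\subsection{A pencil with one pair of non-real branch points}

\begin{Def}
Let $A,B\in\R[x]$ and let $J$ be a compact interval. The pencil
$\Delta_t=tB-A$ is \emph{admissible} over $J$ if $B\ge0$ on $\R$,
$\deg A>\deg B$, $A(\pm\infty)=+\infty$, and for $t\in J$ the polynomial
$\Delta_t$ has real roots, all of them simple.
\end{Def}

The set $\{\Delta_t\ge0\}$ then consists of intervals
$X_1(t)<\dots<X_\nu(t)$. Put
\begin{equation}\label{S}
 S(t)=\sum_{j=1}^\nu(-1)^j\int_{X_j(t)}x^N\sqrt{\Delta_t(x)}\,dx .
\end{equation}

\begin{Prop}\label{pencil}
Let $M\ge1$ and $N\ge N_0$, where $N_0$ is an absolute constant. There
are an admissible pencil with $\deg A=4M+2$ and a real polynomial $R$ of
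degree at most $1+N/2M$ such that $S-R$ changes sign at least $cMN$
times on $J$. One can choose $B$ positive on $\R$ and coprime to $A$.
\end{Prop}

\begin{proof}
1. For a large parameter $L$ put $J=[-L^{2M+1},-1]$ and
\[
 B=\prod_{k=1}^M(x-L^k)^2,\qquad
 A=x^2\prod_{k=1}^M(x-2L^k)(x-\tfrac12L^k)
 \prod_{j=1}^{2M}\Bigl(1-\frac{x}{jL^{M+1}}\Bigr).
\]
Let $q=A/B$. As $L\to\infty$, the function $L^{-2k}q(L^ku)$ tends to
\[
 q_0(u)=u^2\,\frac{(u-2)(u-\frac12)}{(u-1)^2},\qquad 1\le k\le M.
\]
The ratio of the two functions tends to $1$ in $C^1[\frac12,2]$. We have
\[
 \frac{uq_0'}{q_0}=\frac u{u-\frac12}-\frac u{2-u}-\frac2{u-1},
\]
which is at least $1$ on $(\frac12,1)$ and at most $-1$ on $(1,2)$.
Hence for $t<0$ the equation $q=t$ has exactly two roots in
$(\frac12L^k,2L^k)$, both simple.

The function $q$ is also negative on $M$ intervals at the scale
$L^{M+1}$, and nowhere else. At that scale the rescaled function tends
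to $u^2\prod(1-u/j)$ and the rescaled $t\in J$ tends to zero. So each of
these intervals contains exactly two roots, again simple. The pencil is
therefore admissible, with $4M$ real roots, all positive. The two
remaining roots are $z(t)$ and $\bar z(t)$, where $\Im z(t)>0$.

2. The function $\sqrt{\Delta_t}$ has a single-valued branch in the
upper half-plane slit along $[0,z(t)]$. Its boundary values on $\R$ are
imaginary outside the intervals $X_j$. On these intervals they are real,
and we may assume that their signs are $(-1)^j$. Integrate
$x^N\sqrt{\Delta_t}\,dx$ over the boundary of a large slit half-disk and
take the real part. The real axis contributes $S(t)$.

On the semicircle $\sqrt{\Delta_t}=\pm i\sqrt A\,(1-tB/A)^{1/2}$, which
is $i$ times a real Laurent series. So the semicircle contributes
$\pm\pi$ times the coefficient of $x^{-1}$ in
$x^N\sqrt A\,(1-tB/A)^{1/2}$. Since $B/A=O(x^{-2M-2})$, this is a
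polynomial in $t$ of degree at most $1+N/(2M+2)$. Denoting it by $-R$,
we obtain
\begin{equation}\label{cauchy}
 S(t)-R(t)=2\Re\int_0^{z(t)}x^N\sqrt{\Delta_t(x)}\,dx,
\end{equation}
with a branch of the root that is continuous in $t$.

3. For $\tau>0$ the quartic $D_\tau(u)=-(u-1)^2(\tau+q_0(u))$ has
exactly one root $u(\tau)$ in the upper half-plane. The argument of
$u(\tau)$ is not constant. Indeed, it tends to $\pi/2$ as
$\tau\to\infty$, whereas $q_0(iy)$ is real for $y>0$ only if $y=1$. Fix
once and for all $\tau_1<\tau_2$ with $\arg u(\tau_1)\ne\arg u(\tau_2)$.

Let $t=-L^{2k}\tau$ with $\tau\in[\tau_1,\tau_2]$ and $1\le k\le M$. For
large $L$ these values fill $M$ disjoint intervals in $J$. Up to a
positive factor, $\Delta_t(L^ku)$ tends to $u^{2k-2}D_\tau(u)$. Hence,
up to a real factor independent of $\tau$, the integral in
\eqref{cauchy} tends to
\begin{equation}\label{limit}
 u(\tau)^{N+k}\int_0^1\theta^{N+k-1}\sqrt{1-\theta}\;
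 \beta(\theta,\tau)\,d\theta,\qquad
 \beta^2=\frac{D_\tau(\theta u(\tau))}{1-\theta}.
\end{equation}
The function $\beta$ is continuous and has no zeros on
$[0,1]\times[\tau_1,\tau_2]$. For large $N$ the weight concentrates at
$\theta=1$, so the argument of the integral is uniformly close to
$\arg\beta(1,\tau)$. Thus for $N\ge N_0$ the real part of \eqref{limit}
changes sign at least $cN$ times. For large $L$ the same holds for
$S-R$ on each of the $M$ intervals.

4. Finally, add a small generic positive constant to $B$ and keep $R$.
This preserves admissibility and the sign changes.
\end{proof}

\subsection{Joining the ovals}
The sum \eqref{S} involves many ovals, and $t$ is only a rational
function on the plane containing them. The next lemma removes both
defects.

\begin{Lem}\label{join}
Let $A,B,R$ be as in Proposition~\ref{pencil}. For small $\e>0$ there
are real polynomials $H_\e(x,v)$, $P_\e(x,v)$ and a continuous family of
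ovals $\delta_\e(t)\subset\{H_\e=t\}$, $t\in J$, such that
\[
 \lim_{\e\to0}\oint_{\delta_\e(t)}P_\e\,dx=S(t)-R(t),\qquad t\in J.
\]
The degrees in $(x,v)$ are at most $(CM,4)$ for $H_\e$ and
$\bigl(C(M+N),C(1+N/M)\bigr)$ for $P_\e$.
\end{Lem}

\begin{proof}
In this proof the constants in $O(\cdot)$ may depend on $A,B,J,N$, but
not on $\e$.

1. \emph{The Hamiltonian.} Let $q=A/B$. Choose points
$x_0'<x_1<x_1'<\dots<x_\nu<x'_\nu$ with $x_j\in X_j(t)$,
$q(x_j)<\min J$ and $q(x'_j)>\max J$. Let
$E=\pm\prod(x-x_j)^2\prod(x-x'_j)$, with the sign chosen so that
$(-1)^jE\ge0$ on $X_j$.

The ring $\R[x]/(B)$ is a product of local rings with residue field
$\C$, so its unit $-A$ is a square. As $B$ and $E$ are coprime, there is
$b\in\R[x]$ with $B\mid b^2+A$, $E\mid b$ and $\deg b<\deg BE$. Put
\[
 w=b+BEv,\qquad h=\frac{w^2+A}B=h(x,0)+2bEv+av^2,\qquad a=BE^2 .
\]
Then $h$ is a polynomial in $(x,v)$. Where $E\ne0$, the pair $(x,w)$ is
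a coordinate system in which $h=t$ reads $w^2=\Delta_t(x)$. On the
lines $E=0$, and on the graph $\Gamma=\{v=-b/BE\}$, we have $h=q(x)$.

Fix $K$ such that $K/4$ is not a critical value of $a$ and exceeds the
maximum of $a$ on $[x'_0,x'_\nu]$. Define
\[
 H_\e=h+\Pi,\qquad \Pi=Kv^2s(1+s),\qquad s=\e v .
\]
We have $\Pi\ge-Kv^2/4\ge-K(w^2+b^2)/2B^2E^2$. Hence $H_\e\ge q-O(1)$
for large $|x|$. It follows that $x=O(1)$ on $\{H_\e\le\max J\}$, and
then that $-2<s<1$ on this set for small $\e$.

2. \emph{For small $\e$ no real critical point of $H_\e$ has its value
in $J$.} Otherwise take a sequence of such points with $\e\to0$ and with
$x$ and $s$ convergent. The function $h$ has no such points, so
$|v|\to\infty$. If $E(x)=0$, then $w=0$. If $E(x)\ne0$, then
$\partial_xH_\e=0$ reads
\begin{equation}\label{crit}
 Bq'-\frac{B'}Bw^2+2b'w+2w(w-b)\frac{(BE)'}{BE}=0 .
\end{equation}

Suppose first that $w$ is bounded. Then $x$ tends to a zero $x_*$ of
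$E$, so $b\to0$, and \eqref{crit} gives $w\to0$. The equation
$\partial_vH_\e=0$ gives $v\Pi_v=-2w(w-b)/B\to0$. Since $\Pi$ is bounded
and $v\Pi_v-3\Pi=Kv^2s^2$, we get $s\to0$. Therefore
$\Pi=v\Pi_v(1+s)/(3+4s)\to0$, and $H_\e\to q(x_*)\notin J$, a
contradiction.

Suppose now that $|w|\to\infty$. Dividing \eqref{crit} by $w^2$ shows
that $a\ne0$ and $a'=0$ at the limit point. The limits of $H_\e/v^2$ and
$\partial_vH_\e/v$ give $a+Ks(1+s)=0$ and $2a+Ks(3+4s)=0$. Hence
$s=-\frac12$ and $a=K/4$, contrary to the choice of $K$.

3. \emph{The ovals.} By the above, $H_\e^{-1}(J)$ is a finite union of
compact annuli filled by ovals. We have $H_\e<\min J$ on the segments
$\{x=x_j,\ -\frac12\le s\le0\}$. The same holds on the rectangle
\begin{equation}\label{rect}
 x'_0\le x\le x'_\nu,\qquad |s+\tfrac12|\le s_0,
\end{equation}
for some $s_0>0$ independent of $\e$. Also $H_\e\to h$ on compact sets.
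So the points of $\Gamma$ over all $x_j$ lie in one component $\Omega_-$
of $\{H_\e<\min J\}$. Since $\Pi\ge0$ for $s\ge0$, the points of
$\Gamma$ over all $x'_j$ lie in the unbounded component $\Omega_+$ of
$\{H_\e>\max J\}$.

Between two consecutive chosen points, $\Gamma$ crosses $H_\e^{-1}(J)$
exactly once. The annulus it crosses is adjacent to both $\Omega_-$ and
$\Omega_+$. By the Jordan theorem there is only one such annulus. Call
it $\mathcal A_\e$, and let $\delta_\e(t)$ be its ovals, oriented
counterclockwise. They surround $\Omega_-$. Every component of
$h^{-1}(\operatorname{int}J)$ meets $\Gamma$, so each point of this set
belongs to $\mathcal A_\e$ for small $\e$.

4. \emph{Passing to the limit.} Fix $x$ with $a(x)\ne0,K/4$. The set
$\{v:H_\e\in J\}$ has a part that stays bounded as $\e\to0$. On the rest
of it $s$ tends to a simple nonzero root of $a+Ks(1+s)$. There
$|\partial_vH_\e|\to\infty$, so the length of that part tends to zero.

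We also need a majorant. For any $x$ the set consists of at most four
intervals. Let one of them have length $l$, and take $v$ in it with
$|v|\ge l/2$. By Markov's inequality for derivatives of polynomials, the
left side of the identity
\[
 12H_\e-6v\,\partial_vH_\e+v^2\partial_v^2H_\e
 =12h(x,0)+12b\,Ev+2B\,(Ev)^2
\]
is $O(v^2/l^2)$. Hence $(Ev)^2=O(v^2/l^2)$, that is, $l\,|E(x)|=O(1)$.

Let $I_0(t)$ and $I_1(t)$ be the integrals of $f_0=\frac12x^NBE$ and
$f_1=E^2s^2$ over the interior of $\delta_\e(t)$. Note that
$\iint_{h<t}f_0\,dx\,dv=S(t)$. Dominated convergence in $x$, applied
to the region between two ovals, gives
\[
 I_0(t)=k_0(\e)+S(t)+o(1),\qquad I_1(t)=k_1(\e)+o(1).
\]
Here $k_0=O(1/\e)$ by step~1, and $1/k_1=O(\e)$ because the ovals
surround \eqref{rect}. Let $\omega_i=-\bigl(\int_0^vf_i\,dv\bigr)dx$, so
that $\oint\omega_i=I_i$. Then
\[
 P_\e\,dx=\omega_0-k_1^{-1}\bigl(k_0+R(H_\e)\bigr)\,\omega_1
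\]
has the required limit and degrees.
\end{proof}

\subsection{Lowering the degree}

\begin{Thm}\label{lower}
There are absolute constants $c>0$ and $n_0$ with the following
property. For $d\ge n\ge n_0$ there exist a real Hamiltonian of degree
at most $n+1$, a real form of degree at most $d$ and a continuous family
of ovals for which the integral \eqref{ai} changes sign at least
$cn^3d$ times.
\end{Thm}

\begin{proof}
Apply Lemma~\ref{join} with $M=l^2$, and fix $\e$ so small that the
integral has $cMN$ sign changes. For $\eta>0$, the formula
$y=x^l+\eta v$ is a polynomial change of coordinates with polynomial
inverse. In $H_\e$ and $P_\e$ make the Kronecker substitution
\[
 x^{i+jl}v^k\ \longmapsto\ x^iy^j\bigl((y-x^l)/\eta\bigr)^k,
 \qquad 0\le i<l .
\]
In the coordinates $(x,v)$ the new polynomials tend to the old ones as
$\eta\to0$. So the family of ovals and the sign changes persist for
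small $\eta$.

In the coordinates $(x,y)$ the new Hamiltonian has degree at most
$C_1l$, and the new form has degree at most $C_1(l+N/l)$, with $C_1$
absolute. Take $l=\lfloor n/2C_1\rfloor$ and
$N=\lfloor ld/2C_1\rfloor$. The degrees are then as required, and
$MN\ge cn^3d$.
\end{proof}

\begin{Rem}
In particular, $cn^4$ nested limit cycles can be born from one period
annulus of a Hamiltonian field of degree $n$ under a perturbation of
degree at most $n$. This is the order reached in \cite{Lu} with a
nonconstant integrating factor.
\end{Rem}

\section{Wronskians of periods and the Hodge norm}\label{hodge}

\subsection{Notation and standard facts}\label{standard}
Until \S\ref{arbitrary} the Hamiltonian is complex and \emph{generic}.
This means that it has degree $n+1$, its top homogeneous part has no
multiple factors, and it has $\mu=n^2$ distinct critical values. Let
$\Sigma$ be the set of these values and $U=\C\smallsetminus\Sigma$. Let
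$\lambda(t)|dt|$ be the hyperbolic metric of $U$, so that
$\Delta\log\lambda=\lambda^2$.

We use two classical facts \cite{AGV,Ga}, also proved in
\cite[\S2.2]{DLS}. First, in sectors at infinity all periods of $\omega$
are $O(|t|^{d/(n+1)})$. Second, near $a\in\Sigma$ the period over
$\delta$ equals $(\delta\cdot\delta_a)\,\varphi_a(t)\log(t-a)$ plus a
holomorphic function. Here $\delta_a$ is the vanishing cycle, and
$\varphi_a$ is holomorphic and independent of $\delta$.

Put $p=\lfloor d/(n+1)\rfloor+1$. By these facts, the periods around the
punctures of the level curves are polynomials of degree less than $p$.
So the $p$-th derivatives of the periods define a holomorphic section
$f$ of the flat bundle $\mathcal V$ over $U$ formed by the first
cohomology of the compactified level curves. The rank of $\mathcal V$ is
$n(n-1)<\mu$, and its monodromy is integral. Put
\[
 F_0=1,\qquad F_k=f\wedge f'\wedge\dots\wedge f^{(k-1)},
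\]
and let $r$ be the largest $k$ with $F_k\not\equiv0$. The $p$-th
derivatives of the periods are the functions $w=e(f)$, where $e$ is a
flat covector. Locally they form a space of dimension $r$. The Wronskian
of $e_1(f),\dots,e_k(f)$ is
\begin{equation}\label{W}
 W_k=\langle e_1\wedge\dots\wedge e_k,F_k\rangle,\qquad W_0=1 .
\end{equation}

\subsection{The Hodge norm}
The flat Hermitian form $i\int\alpha\wedge\bar\beta$ on $\mathcal V$ is
positive on the holomorphic subbundle $H^{1,0}$ and negative on its
orthogonal complement. Reversing the sign on the complement gives the
Hodge norm $\|\cdot\|$. We extend it to exterior powers.

\begin{Lem}\label{schwarz}
If a flat frame is orthonormal at $t_0$, then at $t_0$ its Gram matrix
$h$ satisfies $\|\partial h\|\le C\lambda$ and
$\|\partial\bar\partial h\|\le C\lambda^2$ in the operator norm. Hence
flat transport along a path of hyperbolic length $L$ changes norms by a
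factor at most $e^{CL}$.
\end{Lem}

\begin{proof}
Lift to the universal covering disk, with $z=0$ over $t_0$. Write
vectors as $(a,b)\in H^{1,0}_{t_0}\oplus H^{0,1}_{t_0}$. By positivity,
$H^{1,0}_z$ is the graph of a holomorphic matrix $\Phi(z)$ with
$\|\Phi\|<1$ and $\Phi(0)=0$. The Schwarz lemma gives
$\|\Phi'(0)\|\le1$. The orthogonal complement of the graph is
$\{(\Phi^*b,b)\}$, whence
\[
 \|(a,b)\|_z^2=|a|^2-|b|^2
 +2\bigl\langle(1-\Phi\Phi^*)^{-1}(b-\Phi a),\,b-\Phi a\bigr\rangle .
\]
Differentiating at $z=0$ gives the bounds.
\end{proof}

\subsection{Subharmonic potentials}
The ratio $\|F_k\|/\|F_{k-1}\|$ is the distance from $f^{(k-1)}$ to the
span of the lower derivatives. Put
$\kappa_k=\|F_{k+1}\|\,\|F_{k-1}\|/\|F_k\|^2$. If the norm on
$\mathcal V$ changes by a bounded factor, so do these distances and
$\kappa_k$, uniformly in $k$.

\begin{Prop}\label{potentials}
There are subharmonic functions $u_0,\dots,u_r$ on $\C$ and a number $m$
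with $\mu^2\le m\le C(nd+n^4)$ such that:
\begin{enumerate}
\item $\log\|F_k\|=u_k-u_0$ on $U$;
\item $\Delta u_k\ge\kappa_k^2$ for $k\ge1$, wherever $F_k\ne0$;
\item each measure $\sigma_k=\Delta u_k/2\pi$ has total mass at most $m$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $F_k(t_0)\ne0$. In a suitable flat frame, orthonormal at $t_0$, the
subspace defined by $F_k$ is the graph of a holomorphic matrix $Z$ with
$Z(t_0)=0$. The derivative $Z'(t_0)$ has rank at most one and norm
$\kappa_k$. Up to a harmonic term, $\log\|F_k\|$ equals
$\frac12\log\det G$, where
\[
 G=h_{11}+h_{12}Z+Z^*h_{21}+Z^*h_{22}Z .
\]
By Lemma~\ref{schwarz}, at $t_0$ we have
\[
 \Delta\log\|F_k\|
 =2\operatorname{tr}(\partial\bar\partial G-\partial G\,\bar\partial G)
 \ge2\kappa_k^2-C\lambda\kappa_k-Ck\lambda^2
 \ge\kappa_k^2-C_0\mu\lambda^2 .
\]
For a constant norm the same computation gives exactly $2\kappa_k^2$,
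which is the Pl\"ucker formula. Now put
\[
 u_0=C_0\mu\log\lambda+P\sum_{a\in\Sigma}\log|t-a|,\qquad
 P=p+(C_0+1)\mu,\qquad m=\mu P,
\]
and define $u_k$ by (1). Then (2) holds.

In a sector at a puncture of $U$, Lemma~\ref{schwarz} shows that norms
of flat vectors grow at most like a power of the logarithm. At
$a\in\Sigma$ the singular parts of all $f^{(j)}$ are multiples of one
constant vector. Each term of the exterior product contains at most one
of them, so $\|F_k\|=O(|t-a|^{-p-k})$. As $\lambda=O(1/|t-a|)$, the
function $u_k$ is bounded above near $a$ and extends subharmonically.

In sectors at infinity the flat coordinates of all $f^{(j)}$ are
bounded, and $\lambda=O(1/|t|)$. Hence $u_k\le m\log|t|+O(1)$, which
gives (3).
\end{proof}

By the representation theorem for subharmonic functions of logarithmic
growth \cite[Ch.~4]{HK}, whenever $u_k(t_0)>-\infty$ we have
\begin{equation}\label{repr}
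 u_k(t)-u_k(t_0)=\int\log\Bigl|\frac{t-\eta}{t_0-\eta}\Bigr|
 \,d\sigma_k(\eta).
\end{equation}
For a straight segment $\gamma\subset U$ that avoids the zeros of $F_r$,
let $\partial_\perp$ be the normal derivative. Put
\[
 \cE(\gamma)=\sum_{k=1}^r\int_\gamma
 \bigl|\partial_\perp\log\|F_k\|\bigr|\,|dt|,\qquad
 \sigma=\sigma_0+\dots+\sigma_r .
\]
A segment is seen from any point at an angle at most $\pi$, and each
zero of $F_r$ is an atom of $\sigma_r$ of mass at least one. Therefore
\begin{equation}\label{budget}
 \cE(\gamma)\le2\pi\mu m,\qquad \sigma(\C)\le\mu m,\qquad
 \#\{F_r=0\}\le m .
\end{equation}
In $U$ the density of $\sigma_0$ is at most $C\mu/\dist(t,\Sigma)^2$. So
\eqref{repr} also gives
\begin{equation}\label{u0}
 |\nabla u_0(t)|\le Cm/\dist(t,\Sigma).
\end{equation}

\subsection{The Rolle inequality}
For a holomorphic $g\not\equiv0$ let
\[
 V_\gamma(g)=\int_\gamma|\Im(dg/g)|
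 =\int_\gamma\bigl|\partial_\perp\log|g|\bigr|\,|dt|
\]
be the total variation of its argument along $\gamma$. The first
assertion below is Voorhoeve's \cite{Vo}.

\begin{Lem}\label{rolle}
If $gg'\ne0$ on a segment $\gamma$, then
$V_\gamma(g)\le V_\gamma(g')+\pi$. If the Wronskians $W_1,\dots,W_r$ in
\eqref{W} do not vanish on $\gamma$, then every $w=e(f)\not\equiv0$
satisfies
\begin{equation}\label{rolleineq}
 V_\gamma(w)\le\pi r+2\sum_{k=1}^rV_\gamma(W_k/W_{k-1}).
\end{equation}
\end{Lem}

\begin{proof}
Assume $\gamma\subset\R$. Put $\psi=g'/g$ and
$\theta=|\operatorname{Arg}\psi|\in[0,\pi]$. Almost everywhere
$\theta'=\operatorname{sign}(\Im\psi)\,\Im(g''/g'-\psi)$. Hence
$|\Im\psi|\le|\Im(g''/g')|-\theta'$, and we integrate.

For the second assertion put $\rho_k=W_k/W_{k-1}$, $w_0=w$ and
$w_k=\rho_k\,(w_{k-1}/\rho_k)'$. By the Frobenius factorization of a
linear differential operator, $w_r=0$. On a generic small translate of
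$\gamma$ the first assertion gives
$V(w_{k-1})\le V(w_k)+2V(\rho_k)+\pi$, where $V(0)=0$. Add these
inequalities and let the translation tend to zero, using Fatou's lemma
on the left.
\end{proof}

\section{Variation of argument in disks and annuli}\label{local}

Fix $w=e(f)\not\equiv0$. In this section $\gamma$ is a segment on which
$w$ and $F_r$ do not vanish, so $V_\gamma(w)$ and $\cE(\gamma)$ depend
continuously on $\gamma$. In Lemmas~\ref{disk} and~\ref{annulus} we
average \eqref{rolleineq} over a family of covectors. The estimates
there apply equally to segments slightly translated in the coordinate
being used. By Fubini's theorem we may therefore assume that for almost
all members of the family the $W_k$ have no zeros on $\gamma$.

\subsection{Disks}
Here the covectors are chosen at random, in the spirit of the
integral-geometric estimates of \cite{NY96}.

\begin{Lem}\label{disk}
Suppose that $\{|t-t_0|<4\rho\}\subset U$ and
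$\gamma\subset\{|t-t_0|\le\rho\}$. Let $D=\{|t-t_0|<2\rho\}$. Then
\[
 V_\gamma(w)\le C\bigl(\mu+\cE(\gamma)+\sigma(D)\bigr).
\]
\end{Lem}

\begin{proof}
Let $|\cdot|$ be the flat norm equal to the Hodge norm at $t_0$. On $D$
the two norms on $\mathcal V$ differ by a factor at most $C$. Let
$e_1,\dots,e_r$ be independent standard complex Gaussian covectors. At a
fixed point with $F_r\neq0$, the numbers $|W_k|/|F_k|$ are distributed
as the moduli of the leading minors of a standard Gaussian matrix. This
has two consequences.

First, $\mathbb E\log|W_k|=\log|F_k|+\mathrm{const}$. So the expected
number of zeros of $W_k$ in $D$ is the Riesz mass of $\log|F_k|$ in $D$.
This mass is at most $C\sigma_k(D)$: the atoms of the two measures
agree, and the densities are compared by the Pl\"ucker formula and
Proposition~\ref{potentials}(2).

Second, expand the $k$-th minor along its last row. The modulus of its
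ratio to the previous minor is distributed as $|\chi|/|\nu_k|$. Here
$\chi$ is a standard Gaussian, and $\nu_k$ is a coordinate of a random
unit vector in $\C^k$. For $k\ge2$ the variable $k|\nu_k|^2$ has mean
$1$ and density at most $1$. Hence
\[
 \phi_k=\log\frac{|W_k|}{|W_{k-1}|}-\log\frac{\|F_k\|}{\|F_{k-1}\|}
 -\tfrac12\log k
\]
satisfies $\mathbb E|\phi_k(t)|\le C$ almost everywhere in $D$.

Split $\phi_k$ into the logarithmic potential of $\Delta\phi_k|_D$ and a
harmonic function. After rescaling $D$ to unit size, this gives
\[
 \int_\gamma|\partial_\perp\phi_k|\,|dt|
 \le C|\Delta\phi_k|(D)+C\rho^{-2}\iint_D|\phi_k| .
\]
The expectation of the right side is at most
$C(1+\sigma_k(D)+\sigma_{k-1}(D))$. Now apply \eqref{rolleineq}.
\end{proof}

\subsection{Two auxiliary lemmas}
On the cylinder $\C/2\pi i\mathbb Z$ we use the kernel
$G(\xi)=\log|2\sinh(\xi/2)|$. It satisfies
$G\le\frac12|\Re\xi|+\log2$, and its mean over a circle
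$\Re\xi=x$ is $|x|/2$. The integral of $|\partial_\perp G|$ over any
horizontal line is at most $\pi$.

\begin{Lem}\label{cylinder}
Let $\phi$ be subharmonic and $2\pi i$-periodic for $|\Re\xi|<2\ell$,
where $\ell\ge4$. Suppose that $\phi\le\phi(\xi_0)+\beta$ for some
$\xi_0$ with $\Re\xi_0=0$ and $\phi(\xi_0)>-\infty$. Then the integral
of $|\partial_\perp\phi|$ over any horizontal segment in
$|\Re\xi|\le\ell$ is at most $C\beta/\ell$.
\end{Lem}

\begin{proof}
Assume $\phi(\xi_0)=0$. By the maximum principle, the Green function of
the cylinder $|\Re\xi|<2\ell$ with pole $\xi_0$ is at least
$\log(2\sinh\ell)-G(\xi-\xi_0)$. This is at least $\ell/5$ for
$|\Re\xi|\le3\ell/2$. So the Riesz measure of $\phi$ on that part has
mass at most $5\beta/\ell$.

Let $\phi_1$ be its convolution with $G$. It contributes at most
$5\pi\beta/\ell$ to the integral. Moreover, $\phi_1\le C\beta$, and its
means over disks of radius $\frac12$ are at least $-C\beta$. Hence the
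harmonic function $\phi_0=\phi-\phi_1$ is at most $C\beta$ for
$|\Re\xi|\le11\ell/8$, and $\phi_0(\xi_0)\ge-C\beta$. By Harnack's
inequality $|\phi_0|\le C\beta$ for $|\Re\xi|\le5\ell/4$. Its Fourier
expansion then gives $|\partial_\perp\phi_0|\le C\beta e^{-\ell/4}$ for
$|\Re\xi|\le\ell$.
\end{proof}

Integrality of the monodromy enters only through the next lemma.

\begin{Lem}\label{flag}
Let $v_1,v_2,\dots$ be an orthonormal basis of a Hermitian space of
dimension at most $\mu$. Let $T$ be an operator on the dual space with
$\|T\|\le C$ and with characteristic polynomial in $\mathbb Z[x]$. Then
there is a basis $e_1,e_2,\dots$ of unit generalized eigenvectors of $T$
such that for all $k$
\[
 |\langle e_1\wedge\dots\wedge e_k,\,v_1\wedge\dots\wedge v_k\rangle|
 \ge e^{-C\mu^2}.
\]
\end{Lem}

\begin{proof}
Let $E_j$ be the generalized eigenspaces, with eigenvalues $\tau_j$ and
dimensions $m_j$. Choose an orthonormal basis in each. The volume
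spanned by all these vectors is the product of the moduli of the
determinants of the projections $E_j\to E_{\le j}/E_{<j}$, where
$E_{<j}=\bigoplus_{i<j}E_i$.

The operator $\prod_{i<j}(T-\tau_i)^{m_i}$ induces a map
$E_{\le j}/E_{<j}\to E_j$ of norm at most $C^\mu$. Its composition with
the projection has determinant $\prod_{i<j}(\tau_j-\tau_i)^{m_im_j}$. So
the volume is at least
\[
 C^{-\mu^2}\prod_{i<j}|\tau_j-\tau_i|^{m_im_j}\ge C^{-\mu^2},
\]
because $\prod_{i\ne j}(\tau_j-\tau_i)^{m_im_j}$ is a nonzero
Galois-invariant algebraic integer.

The entries of the matrix $(e_i(v_j))$ have modulus at most $1$. Expand
its determinant repeatedly along the last column. This orders the $e_i$
so that every leading minor is at least $C^{-\mu^2}/\mu!$ in modulus.
\end{proof}

\subsection{Wide annuli}
In the rest of this section $t=t_*+\rho e^\xi$, and $\gamma$ is a real
segment in the coordinate $\xi$.

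\begin{Lem}\label{annulus}
Let $\ell\ge\mu$, and suppose that the annulus $|\Re\xi|<4\ell$ lies in
$U$. Let $\mathcal A$ be the annulus $|\Re\xi|<2\ell$, and let
$\gamma\subset[-\ell,\ell]$. Then
\[
 V_\gamma(w)\le C\Bigl(\mu+\frac{\mu^3}\ell\log\frac{2\ell}\mu
 +\cE(\gamma)+\sigma(\mathcal A)\Bigr).
\]
\end{Lem}

\begin{proof}
1. Let $P_k$ be the convolution of $G$ with $\sigma_k|_{\mathcal A}$,
for $1\le k\le r$. On $\mathcal A$ we have
$P_k\le3\ell\sigma_k(\mathcal A)$, and $u_k-P_k$ is harmonic. The
circular means of $G$ are nonnegative, so there is
$\xi_0\in[0,2\pi i)$ with $\sum_kP_k(\xi_0)\ge0$. In particular
$F_r(\xi_0)\ne0$.

Trivialize $\mathcal V$ flatly over the strip, and let $|\cdot|$ be the
Hodge norm at $\xi_0$. On $\mathcal A$ the hyperbolic metric is at most
$C|d\xi|/\ell$. So on the rectangle $|\Re\xi|<2\ell$,
$0\le\Im\xi\le2\pi$, we have $|F_k|\le C^k\|F_k\|$. Also, the monodromy
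$T$ acting on covectors satisfies $|T^{\pm1}|\le e^{C/\ell}$.

By Lemma~\ref{flag} there are unit generalized eigenvectors $e_k$ of $T$
such that $\Theta_k=e_1\wedge\dots\wedge e_k$ satisfies
\begin{equation}\label{low}
 |\langle\Theta_k,F_k(\xi_0)\rangle|\ge e^{-C\mu^2}\|F_k(\xi_0)\| .
\end{equation}

2. Write $T=T_sT_u$ with commuting semisimple and unipotent factors.
Then $T_s\Theta_k=e^{2\pi i\alpha_k}\Theta_k$, where $\alpha_0=0$ and
$|\Im(\alpha_k-\alpha_{k-1})|\le C/\ell$. The polyvector
\[
 \Theta_k(\zeta)=T_u^\zeta e_1\wedge\dots\wedge T_u^\zeta e_k
\]
is a polynomial in $\zeta$ of degree at most $\mu^2$. For integers
$0\le j\le\mu^2$ we have
$\Theta_k(j)=e^{-2\pi ij\alpha_k}T^j\Theta_k$, so
$|\Theta_k(j)|\le e^{Ckj/\ell}\le e^{C\mu^2}$. Newton's interpolation
formula gives $|\Theta_k(\zeta)|\le\bigl(C(1+|\zeta|/\mu^2)\bigr)^{\mu^2}$.
Thus
\begin{equation}\label{up}
 \log|\Theta_k(\zeta)|\le C\beta\quad\text{for }|\zeta|\le3\ell^2,
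 \qquad\text{where }\beta=\mu^2\log(2\ell/\mu).
\end{equation}

3. The function
\[
 g_k(\xi,\zeta)=e^{-\alpha_k\xi}
 \bigl\langle\Theta_k(\zeta-\xi/2\pi i),F_k(\xi)\bigr\rangle
\]
is $2\pi i$-periodic in $\xi$. Let $\zeta$ range over the disk
$\mathcal D$ of radius $2\ell^2$ centered at $\xi_0/2\pi i$. For fixed
$\zeta$ the function
\[
 \phi=\log|g_k(\xi,\zeta)|+\Re\alpha_k\Re\xi-\log\|F_k\|+P_k
\]
is periodic and subharmonic. By \eqref{up} it is at most
$C\beta+3\ell\sigma_k(\mathcal A)$. By \eqref{low} and subharmonicity in
$\zeta$, the mean of $\phi(\xi_0)$ over $\mathcal D$ is at least
$P_k(\xi_0)-C\beta$. Apply Lemma~\ref{cylinder} and sum over $k$. By the
choice of $\xi_0$,
\begin{equation}\label{frozen}
 \operatorname*{mean}_{\zeta\in\mathcal D}\
 \sum_{k=1}^rV_\gamma\bigl(g_k(\cdot,\zeta)\bigr)
 \le C\bigl(\mu\beta/\ell+\cE(\gamma)+\sigma(\mathcal A)\bigr).
\end{equation}

4. Use \eqref{rolleineq} with the flat covectors $T_u^be_k$, and average
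over the disk $|b|\le\ell^2$. The Wronskians are
$W_k=e^{\alpha_k\xi}g_k(\xi,b+\xi/2\pi i)$, so
\[
 \frac{\partial_\xi W_k}{W_k}=\alpha_k+\frac{\partial_\xi g_k}{g_k}
 +\frac1{2\pi i}\,\frac{\partial_\zeta g_k}{g_k}.
\]
The first terms enter only through $\Im(\alpha_k-\alpha_{k-1})$ and
contribute at most $C\mu$.

For fixed $\xi\in\gamma$, the point $\zeta=b+\xi/2\pi i$ ranges over a
disk of radius $\ell^2$ inside $\mathcal D$. So the second terms
contribute at most a constant times \eqref{frozen}.

Finally, $g_k$ has degree at most $\mu^2$ in $\zeta$. The mean of
$|\partial_\zeta g_k/g_k|$ over that disk is therefore at most
$2\mu^2/\ell^2$, and the third terms contribute at most $C\mu^3/\ell$.
\end{proof}

\subsection{Annuli without apparent singularities}
Suppose that an annulus $0<\Re\xi<2X$ lies in $U$ and contains no zero
of $F_r$. The functions $e(f)$ are then the solutions of a scalar
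Picard--Fuchs equation
\begin{equation}\label{ode}
 \partial_\xi^rw+p_1\partial_\xi^{r-1}w+\dots+p_rw=0
\end{equation}
with holomorphic periodic coefficients. The next lemma plays the role of
the coefficient bound in \cite[Theorem~2]{NY}. It needs no normalization
of $H$.

\begin{Lem}\label{coeff}
For $1\le\Re\xi\le2X-1$ we have $|p_j|\le K^j$, where $K=C_2\mu^3m$ and
$C_2$ is a sufficiently large absolute constant.
\end{Lem}

\begin{proof}
Let $\xi_0$ be at distance at least $\frac12$ from the boundary of the
strip, and let $t_0$ be its image. Put
\[
 Q(\xi_0)=m+\int\frac{|t_0-t_*|}{|t_0-\eta|}\,d\sigma(\eta).
\]
Choose flat covectors, orthonormal at $t_0$, with
$|W_k(t_0)|=\|F_k(t_0)\|$ for all $k$. By \eqref{repr}, \eqref{u0} and
Lemma~\ref{schwarz}, we have $|W_k|\le C|W_k(t_0)|$ on the disk
$|\xi-\xi_0|\le1/Q$. The Wronskians with respect to $\xi$ are
$(t-t_*)^{k(k-1)/2}W_k$. They satisfy the same inequality, since
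$Q\ge\mu^2$.

Hence on a disk of radius $c/Q$ these Wronskians do not vanish, and
their logarithmic derivatives are at most $CQ$. There the operator
\eqref{ode} factors as $(\partial_\xi-a_r)\cdots(\partial_\xi-a_1)$ with
$|a_k|\le CQ$. Expand the product, applying Cauchy's estimate on $r$
successively smaller disks. This gives
$|p_j(\xi_0)|\le\binom rj(CrQ)^j$, so $|p_j|^{1/j}\le Cr^2Q$.

The left side is subharmonic. By \eqref{budget}, the mean of $Q$ over a
disk of radius $\frac12$ is at most $C\mu m$.
\end{proof}

Far from the boundary, \eqref{ode} is close to an equation with constant
coefficients. We treat it by the usual method of asymptotic integration
\cite{Le}.

\begin{Lem}\label{quiet}
Let $\ell_0=K^3$. If $\gamma\subset[\ell_0,2X-\ell_0]$, then
$V_\gamma(w)\le C\mu$.
\end{Lem}

\begin{proof}
By symmetry it suffices to consider $[\ell_0,X]$. Let $p_j^0$ be the
constant Fourier coefficient of $p_j$. Lemma~\ref{coeff} gives
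$|p_j-p_j^0|\le CK^je^{-\Re\xi}$ for $2\le\Re\xi\le X$. The roots
$\alpha_j$ of $z^r+\sum p^0_jz^{r-j}$ satisfy $|\alpha_j|\le2K$. Order
them by increasing real part.

In the variables $Y_1=w$, $Y_{j+1}=(\partial_\xi-\alpha_j)Y_j$ the
equation becomes
\[
 Y'=(A+Q(\xi))Y,\qquad\|Q(\xi)\|\le(CK)^re^{-\Re\xi}.
\]
Here $A$ has the $\alpha_j$ on its diagonal and ones just above it.

The monodromy along the circle $\Re\xi=X$ differs from $e^{2\pi iA}$ by
at most $e^{CK}(CK)^re^{-X}$. So its characteristic polynomial is at
most $e^{CrK-X}$ in modulus at $e^{2\pi i\alpha_j}$. Some eigenvalue
therefore lies within $e^{CK-X/r}\le1/X$ of that point. The circle has
hyperbolic length at most $C/X$, so the moduli of the eigenvalues lie
between $e^{-C/X}$ and $e^{C/X}$. Hence
\begin{equation}\label{imag}
 |\Im\alpha_j|\le C/X .
\end{equation}

Take the fundamental matrix equal to the identity at $\xi=X$. Let
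$\Omega(x)$ be the exterior product of its first $k$ columns, divided by
$e^{\Lambda(x-X)}$, where $\Lambda=\alpha_1+\dots+\alpha_k$. Let $A_k$
and $Q_k$ be the derivations induced by $A$ and $Q$ on the $k$-th
exterior power, and put $\widehat A=A_k-\Lambda$. Since
$\widehat A\,\Omega(X)=0$,
\[
 \Omega(x)=\Omega(X)-\int_x^Xe^{-(\tau-x)\widehat A}\,
 Q_k(\tau)\,\Omega(\tau)\,d\tau .
\]

The diagonal entries of $\widehat A$ have nonnegative real parts. Its
off-diagonal part has norm at most $r$ and lowers the sum of the indices
by one. So the expansion of the exponential in powers of this part
terminates, and $\|e^{-\tau\widehat A}\|\le(1+r\tau)^{r^2}$ for
$\tau\ge0$. For $x\ge\ell_0$, the integral of the norm of the kernel is
thus at most $e^{-x/2}$. Consequently
\[
 |\Omega(x)-\Omega(X)|\le2e^{-x/2},\qquad|\Omega'(x)|\le CrKe^{-x/2}.
\]

The first coordinate of $\Omega$ stays close to $1$, and its argument
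varies by at most $1$. Multiplied by $e^{\Lambda(x-X)}$, this coordinate
is the Wronskian of the first $k$ solutions with respect to $\xi$. That
Wronskian differs from $W_k$ by a factor with constant argument on
$\gamma$. By \eqref{imag}, $V_\gamma(W_k/W_{k-1})\le C$, and
\eqref{rolleineq} completes the proof.
\end{proof}

\section{Counting the zeros}

\subsection{Variation of argument along an arbitrary segment}

\begin{Thm}\label{variation}
Let $H$ be generic. For any segment $\gamma\subset U$ and any branch
$I\not\equiv0$ of a period of $\omega$,
\[
 V_\gamma(I)\le Cn^3(d+n^3).
\]
\end{Thm}

\begin{proof}
If $w=I^{(p)}$ vanishes identically, then $I$ is a polynomial and
$V_\gamma(I)\le\pi p$. Otherwise, by Fatou's lemma, we may move $\gamma$
off the zeros of $I,I',\dots,I^{(p)}$ and $F_r$. Then
$V_\gamma(I)\le\pi p+V_\gamma(w)$, so it suffices to prove
$V_\gamma(w)\le C\mu m$. After an affine change of $t$, assume
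$\gamma\subset\R$.

1. \emph{Radial pieces.} Let $\Sigma^*=\Sigma\cup\Re\Sigma$. Cut
$\gamma$ at the points of $\Re\Sigma$ and midway between consecutive
ones. By symmetry it suffices to treat the pieces that lie to the right
of their nearest point $t_*\in\Re\Sigma$. There are at most $\mu$ of
them. Omitting arbitrarily short intervals, write each piece as
$t=t_*+e^x$, $x_-\le x\le x_+$. On it $\dist(t,\Sigma^*)=e^x$.

Mark the endpoints $x_\pm$ and all numbers $\log|a-t_*|$,
$a\in\Sigma^*$, that lie between them. We claim that the marks of all
pieces can be covered by $C\mu$ unit intervals.

For an interior mark $x=\log|a-t_*|$, consider the disk of radius
$e^x/2$ centered at $t_*+e^x$. Its hyperbolic area in
$\C\smallsetminus\{a,t_*\}$ is at least $c$, so the same holds in
$\C\smallsetminus\Sigma^*$. Take one such disk for each interval
$[j,j+1)$, $j\in\mathbb Z$, that contains an interior mark. These disks
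have bounded overlap, as those of different pieces lie in disjoint
vertical strips. The total area of $\C\smallsetminus\Sigma^*$ is less
than $4\pi\mu$, which proves the claim.

2. \emph{Near the marks.} Call the distance from $x$ to the nearest mark
its \emph{depth}. Cut the set of points of depth at most $4\mu$ by the
grid $\frac15\mathbb Z$. This gives at most $C\mu^2$ segments. Apply
Lemma~\ref{disk} to each, with $t_0$ its left endpoint and
$\rho=(t_0-t_*)/4$. The disks $D$ have bounded overlap. By
\eqref{budget}, the total contribution is at most $C(\mu^3+\mu m)$.

3. \emph{The gaps.} There remain at most $C\mu$ gaps between consecutive
marks. Each gap defines an annulus around $t_*$ that is free of
$\Sigma^*$. Shorten each gap by $1$ at both ends. The annuli are then
pairwise disjoint. This is clear when the centers coincide. For centers
$t_*<t_*'$, the ratio $|t-t'_*|/|t_*-t'_*|$ lies in $[\frac12,\frac32]$
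on the first annulus and outside $(1/e,e)$ on the second.

In each gap, start at depth $4\mu$ from either end and move to the
middle. From a point $x$ make a step of length
$\ell=\min(\frac14\operatorname{depth}(x),\ell_0)$, truncating the last
step at the middle. To each step attach the annulus $\mathcal A$ given
by $\bigl|\log|t-t_*|-x\bigr|<2\ell$. These annuli have bounded overlap.
So by \eqref{budget} the terms $\cE$ and $\sigma$ in
Lemma~\ref{annulus} add up to at most $C\mu m$. We count the other
terms separately for three kinds of steps.

Steps with $\ell<\ell_0$ have $\ell=\mu(5/4)^j$. By Lemma~\ref{annulus}
they contribute at most $C(\mu\log m+\mu^2)$ for each gap.

Steps with $\ell=\ell_0$ whose annulus contains a zero of $F_r$ number
at most $Cm$ in all, by \eqref{budget}. By Lemma~\ref{annulus} each
contributes at most $C\mu$.

The remaining steps form at most $C(m+\mu)$ maximal runs. By
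Lemma~\ref{quiet} each run contributes at most $C\mu$.

Since $m\ge\mu^2$, the sum of all contributions is at most $C\mu m$.
\end{proof}

\subsection{Arbitrary Hamiltonians}\label{arbitrary}

\begin{Thm}\label{upper}
Let $H$ be any complex polynomial of degree at most $n+1$, and $\omega$
any polynomial form of degree at most $d$. Let
$\delta(t)\subset\{H=t\}$ be a continuous family of cycles that avoid
the critical points of $H$, with $t$ in an open triangle or an open
interval. If the integral \eqref{ai} does not vanish identically, it has
at most $Cn^3(d+n^3)$ zeros there, counted with multiplicities.
\end{Thm}

\begin{proof}
Fix finitely many zeros. By the implicit function theorem, a family over
a compact interval extends to a complex neighborhood of it. So in both
cases the chosen zeros lie inside a closed triangle near which the
family is defined. We may assume that $I\ne0$ on its boundary.

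For the same reason the cycles persist when $H$ is replaced by a close
generic polynomial. The new integral is holomorphic near the triangle,
even if the triangle contains critical values, and it is uniformly close
to $I$. By Rouch\'e's theorem it has as many zeros inside as $I$ has.
Move the sides slightly off the critical values. The argument principle
and Theorem~\ref{variation}, applied to the three sides, give the bound.
\end{proof}

\begin{Cor}\label{sharp}
If $n\ge2$ and $d\ge n^3$, then $cn^3d\le Z(n,d)\le Cn^3d$.
\end{Cor}

\begin{proof}
Combine Theorems~\ref{lower} and~\ref{upper}. For $n<n_0$, use
$H=x^2+y^2$ and the forms $R(H)\,x\,dy$, which give
$\lfloor d/2\rfloor-1$ zeros.
\end{proof}

\begin{Cor}\label{total}
$Z_{\rm tot}(n,d)\le n(2n-1)\,Z(n,d)\le Cn^5(d+n^3)$.
\end{Cor}

\begin{proof}
Choose one oval in each of finitely many distinct maximal families. To
each chosen oval assign the region inside it and outside all the chosen
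ovals that it surrounds. This region contains a critical point.
Otherwise the gradient flow would make it an annulus filled by ovals,
and its two boundary ovals would belong to one family.

The regions are disjoint, and no component of the real critical set
meets an oval. That set is defined by equations of degree at most $n$ in
$\R^2$, so it has at most $n(2n-1)$ components \cite{Mi}. Hence there
are at most $n(2n-1)$ maximal families.
\end{proof}

\subsection{Discussion}\label{discussion}
For $d=n$ we have shown $cn^4\le Z(n,n)\le Cn^6$. The gap comes from the
term $n^4$ in the bound $m$ for the number of zeros of $F_r$. The same
order appears in Marde\v si\'c's estimate \cite{Ma} for the multiplicity
of a single zero, and we do not know how to reduce it. Nor do we know
whether the extra factor in Corollary~\ref{total} is needed: our
examples use a single family of ovals.

\begin{Prob}
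Is $Z(n,d)\le Cn^3d$ for all $d\ge n$? Does the same bound hold for
$Z_{\rm tot}(n,d)$, at least up to a power of $\log n$?
\end{Prob}

\end{document}
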